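\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fthm}{Theorem}
\renewcommand{\thefthm}{\Alph{fthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\bW}{\mathbb W}
\newcommand{\bR}{\mathbf R}
\newcommand{\bv}{\mathbf v}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
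\newcommand{\gb}{\mathfrak b}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gu}{\mathfrak u}
\newcommand{\fC}{\mathfrak C}
\newcommand{\tg}{\widetilde{\mathfrak g}}
\newcommand{\tb}{\widetilde{\mathfrak b}}
\newcommand{\tn}{\widetilde{\mathfrak n}}
\newcommand{\wth}{\widetilde{\mathfrak h}}
\newcommand{\tI}{\widetilde I}
\newcommand{\tP}{\widetilde P}
\newcommand{\tW}{\widetilde W}

\title{A Laplacian proof of higher level BGG reciprocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Kato's higher level BGG reciprocity for current
algebras. We cut down the free cyclic module over the positive nilpotent
subalgebra by discarding all weights outside a ball, and show that the quotient
carries an inner product of nonnegative curvature. The $\Ext$-orthogonality of
thin and thick Demazure modules and the filtrations that relate adjacent levels
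then follow from two Laplacian identities. The proof needs no induction on the
level, no level one input and no case analysis, and it applies to every affine
type. It also shows that, for any symmetrizable Kac--Moody algebra, a Demazure
module twisted by a dominant character has a Demazure filtration.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $\tg$ be an affine Kac--Moody algebra over $\C$, let $\tg_{\ge0}$ be its
part of nonnegative degree, and let $\g\subset\tg_{\ge0}$ be the simple Lie
algebra given by the nodes other than $0$. Write $P^+$ for the dominant integral
weights of $\g$ and $V_\la$ $(\la\in P^+)$ for its simple finite-dimensional
modules. The BGG reciprocity for current algebras \cite{BCM,BBCKL,CI15} expresses
an $\Ext$-orthogonality between local and global Weyl modules.

Suppose that $\tg$ is of type $\mathsf{ADE}$, or is twisted and not of type
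$\mathsf A_{2\ell}^{(2)}$. Then the local Weyl modules are finite-dimensional
(\emph{thin}) Demazure modules of level one, and the global ones are quotients of
infinite-dimensional (\emph{thick}) Demazure modules \cite{KL19,CK20}. For these
types, Kato \cite{Kat22} discovered that the orthogonality persists at every
level, and that adjacent levels are tied together by a reciprocity law. The
purpose of this paper is to give a simple proof of his theorem. Our proof does
not need the restriction on the type.

Let $\mathcal C$ be the category of $[\tg_{\ge0},\tg_{\ge0}]$-modules that are
semisimple over $\g$. Let $W^{(k)}_\la$ and $\bW^{(k)}_\la$ be Kato's modules and
$P_\la$ the projective cover of $V_\la$; see \S\ref{subsec:affine} for the
definitions.

\begin{fthm}[Kato; $\doteq$ Corollaries~\ref{cor:dict} and~\ref{cor:dual},
Theorem~\ref{thm:branch}]\label{f:main}
Let $\tg$ be of any affine type, let $k\in\Z_{>0}$, and let $\la,\mu\in P^+$.
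\begin{enumerate}
\item Both $W^{(k)}_\la$ and $\bW^{(k)}_\la$ are graded $\tg_{\ge0}$-modules with
head $V_\la$.
\item $W^{(k)}_\la$ is a thin Demazure module of level $k$.
\item $\Ext^p_{\mathcal C}(\bW^{(k)}_\la,(W^{(k)}_\mu)^*)$ is $\C$ if $p=0$ and
$V_\la\cong V_\mu^*$, and is zero otherwise.
\item $W^{(k)}_\la$ is filtered by modules $W^{(k+1)}_\nu$, and
$\bW^{(k+1)}_\la$ is filtered by modules $\bW^{(k)}_\nu$ $(\nu\in P^+)$.
\item $P_\la$ is filtered by modules $\bW^{(k)}_\nu$, and the graded
multiplicities satisfy
\[
(P_\la:\bW^{(k)}_\mu)_q=[W^{(k)}_\mu:V_\la]_q,\qquad
(\bW^{(k+1)}_\la:\bW^{(k)}_\mu)_q=(W^{(k)}_\mu:W^{(k+1)}_\la)_q .
\]
\end{enumerate}
\end{fthm}

The versions of these statements for the Iwahori subalgebra are proved at the
same time.

The proof in \cite{Kat22}, which is the only earlier one that we know, is an
induction on $k$. It starts from the level one theory of \cite{CK20}, which is
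tied to nonsymmetric Macdonald polynomials. The inductive step uses derived
Demazure functors, global bases, a lifting theorem for morphisms, and an
inspection of each affine Dynkin diagram. We use none of these, nor the Demazure
character formula. The results that we import are the textbook facts listed in
\S\ref{subsec:KM}.

Most of our argument is valid for symmetrizable Kac--Moody algebras, and so it
also gives the following.

\begin{fthm}[$\doteq$ Theorem~\ref{thm:joseph}]\label{f:joseph}
Over a symmetrizable Kac--Moody algebra, the tensor product of a thin Demazure
module with a dominant integral character of the Borel subalgebra is filtered by
thin Demazure modules.
\end{fthm}

In finite type this is due to Polo and Mathieu \cite{Pol89,Mat89}, and for
symmetric Cartan matrices to Joseph \cite{Jos06}. The general case is mentioned
as an expectation in \cite{GRV26}.

\medskip
\noindent\textit{Outline of the proof of Theorem~\ref{f:main}.}
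\smallskip

Let $\tb=\wth\oplus\tn$ be the Borel subalgebra. For a \emph{real} weight $x$,
let $A(x)$ be the largest $\tb$-module generated by a vector of weight $x$ whose
other weights $\nu$ all satisfy $|\nu|^2<|x|^2$. There are three steps.
\begin{itemize}
\item \textit{Positivity.} We give $A(x)$ an inner product for which the
Laplacian on $\tn$-chains of weight $\nu$ is $\frac12(|x|^2-|\nu|^2)+\bR$, where
$\bR$ is a curvature term. A short induction on $\nu$ shows that $\bR\ge0$
(Proposition~\ref{prop:pos}). This is the main new point.
\item \textit{Vanishing.} Hence $A(x)$ has no $\tn$-homology inside the ball,
which gives the $\Ext$-orthogonality. Curvatures add under tensor products, and a
Bochner identity shows that $H_1(\tn,A(x)\otimes A(y))$ has no strictly
antidominant weights. This gives the filtrations.
\item \textit{Identification.} One diagonal entry of the inequality $\bR\ge0$
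shows that the truncated modules with integral weights embed into integrable
$\tg$-modules. They are therefore the thin and thick Demazure modules.
\end{itemize}

Several ingredients are borrowed. Ordering weights by their norm goes back to
van der Kallen \cite{vdK89}. Kato characterizes his modules by such a norm
condition in \cite[\S5.3]{Kat22}. On the thick side he deduces this from the
orthogonality, whereas we start from it. Lemma~\ref{lem:kostant} is Kostant's
computation \cite{Kos61}, carried out for a module over $\tb$ alone, and our
inner product imitates the proof of unitarity in \cite[\S11.7]{Kac}.
Lemma~\ref{lem:bochner} is an algebraic form of Nakano's identity \cite{Nak55},
which was brought to loop algebras by Teleman \cite{Tel95} (see also
\cite{Slo12}). The reduction from $p$-chains to $1$-chains resembles Garland's
method \cite{Gar73}. Finally, Lemma~\ref{lem:step} uses Joseph's functor
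\cite{Jos85}, and \S\ref{subsec:critproof} adapts the standard argument for good
filtrations \cite{Don81,CPS88}.

\medskip
\noindent\textit{Plan of the paper.}
\smallskip

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:van} contains
\textit{Positivity} and \textit{Vanishing}, and Section~\ref{sec:dem} contains
\textit{Identification}. The orthogonality theorem and the filtration criterion
are stated in Section~\ref{sec:statement} and proved in Section~\ref{sec:proof}.
Section~\ref{sec:branch} derives the branching rules.

\section{Preliminaries}\label{sec:prelim}

\subsection{Kac--Moody algebras}\label{subsec:KM}

Unless we say that it is affine, $\tg$ is any symmetrizable Kac--Moody algebra.
It has Cartan subalgebra $\wth$, Chevalley generators $E_i,F_i$ and simple roots
$\al_i$ $(i\in\tI)$, Borel subalgebra $\tb=\wth\oplus\tn$, and Weyl group $\tW$.
Let $Q_+=\sum_i\Z_{\ge0}\al_i$, with height function $\hgt$, and write
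$\mu\le\nu$ if $\nu-\mu\in Q_+$. Fix a weight lattice $\tP\subset\wth^*_\R$
containing the roots, a standard invariant form with $(\al_i,\al_i)>0$, and
$\rho\in\wth_\R^*$ with $\langle\rho,\al_i^\vee\rangle=1$ for all $i$. We call
$|\nu|^2:=(\nu,\nu)$ the \emph{norm} of $\nu$; it may be negative.

For dominant $\La\in\tP$, let $L(\La)$ be the simple module of highest weight
$\La$. Its restricted dual $L(\La)^\vee$ has lowest weight $-\La$. The
$\tb$-submodule generated by an extremal weight vector is called a \emph{thin
Demazure module} in the case of $L(\La)$, and a \emph{thick Demazure module} in
the case of $L(\La)^\vee$.

We use the following classical results.
\begin{enumerate}
\item[(K1)] $\tg$ is defined by the Chevalley--Serre relations, and integrable
highest weight modules are simple \cite[Theorem~9.11, Corollary~10.4]{Kac}.
\item[(K2)] A weight of $L(\La)$ of norm $|\La|^2$ lies in $\tW\La$
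\cite[Proposition~11.4]{Kac}.
\item[(K3)] Let $\tn_\R$ be the real Lie algebra generated by the $E_i$, and let
$\sigma$ be the anti-involution of $\tg$ that fixes $\wth$ and exchanges $E_i$
with $F_i$. Then $\langle X,Y\rangle:=(X,\sigma Y)$ is positive definite on
$\tn_\R$ \cite[Theorem~11.7]{Kac}.
\item[(K4)] Give $\bigwedge\tn_\R$ the induced inner product, and let
$\partial_0$ be the boundary map for homology with trivial coefficients. Then
$\square_0:=\partial_0\partial_0^*+\partial_0^*\partial_0$ acts in weight
$\gamma$ by the scalar $(\rho,\gamma)-\frac12|\gamma|^2$
(\cite{Kos61,Gar75,Kum84}; see \cite[\S3.4]{Kum02}).
\item[(K5)] If $V$ is a finite-dimensional semisimple module over a reductive Lie
algebra $\gl$, and $\mathfrak n$ is the nilradical of a Borel subalgebra of
$[\gl,\gl]$, then the zero weight space of $H_p(\mathfrak n,V)$ is $V^{\gl}$ for
$p=0$ and vanishes for $p>0$ \cite{Kos61}.
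\end{enumerate}

\subsection{Categories of modules}\label{subsec:cat}

For $J\subset\tI$, put $Q_J=\sum_{i\in J}\Z\al_i$. Suppose that $J$ is of finite
type. Let $\gp_J=\gl_J\oplus\gu_J\supset\tb$ be the corresponding parabolic
subalgebra, with $\wth\subset\gl_J$, and let $w_J$ be the longest element of the
Weyl group of $\gl_J$. Set
\[
\tP_J^-:=\{\la\in\tP\mid\langle\la,\al_i^\vee\rangle\le0\text{ for }i\in J\},
\qquad \la^*:=-w_J\la .
\]
For $\la\in\tP_J^-$, let $V(\la)$ be the simple $\gl_J$-module of \emph{lowest}
weight $\la$, with $\gu_J$ acting by zero. Thus $V(\la)^*\cong V(\la^*)$.

Let $\fC_J$ be the category of $\gp_J$-modules that are direct sums of modules
$V(\la)$ over $\gl_J$. We call these summands \emph{constituents}. The module
$P(\la):=U(\gp_J)\otimes_{U(\gl_J)}V(\la)$ is the projective cover of $V(\la)$ in
$\fC_J$. An object $M$ is \emph{bounded} if $\bigoplus_{\mu\le\nu}M_\mu$ is
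finite-dimensional for every $\nu$. A nonzero bounded object has a minimal
weight, and every minimal weight $\mu$ gives a quotient $V(\mu)$.

For $\wth$-semisimple $\tb$-modules $M,N$, we put
\[
T_p(M,N):=H_p(\tn,M\otimes N)_0 .
\]
This is symmetric in $M$ and $N$, and
$T_p(M\otimes\C_\xi,N)=T_p(M,N\otimes\C_\xi)$.

\begin{lem}\label{lem:ext}
For $M,N\in\fC_J$ with $N$ bounded, we have
$T_p(M,N)\cong H_p(\gu_J,M\otimes N)^{\gl_J}$ and
$\Ext^p_{\fC_J}(M,N^\vee)\cong T_p(M,N)^*$.
\end{lem}

\begin{proof}
The first isomorphism follows from (K5) and the Hochschild--Serre spectral
sequence of $\gu_J\subset\tn$. The Koszul complex
$U(\gp_J)\otimes_{U(\gl_J)}(\bigwedge^\bullet\gu_J\otimes M)$ is a projective
resolution of $M$. Applying $\Hom(-,N^\vee)$ to it gives the dual of the complex
$(\bigwedge^\bullet\gu_J\otimes M\otimes N)^{\gl_J}$, whence the second
isomorphism.
\end{proof}

\subsection{The affine case}\label{subsec:affine}

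When $\tg$ is affine, we write $\tI=I\sqcup\{0\}$ and
$\wth=\h\oplus\C K\oplus\C d$ as in \cite[Chapter~6]{Kac}, so that
$\gp_I=\tg_{\ge0}$ and $\gl_I=\g+\wth$. Let $P$ be the weight lattice of $\g$,
and put $w_0=w_I$ and $\la^\dagger=-w_0\la$ for $\la\in P$. We denote by
$\la+k\La_0+m\delta$ the weight that restricts to $\la$ on $\h$ and takes the
values $k$ (the \emph{level}) on $K$ and $m$ (the \emph{degree}) on $d$. In type
$\mathsf A^{(2)}_{2\ell}$, this $\delta$ is half of the primitive imaginary root.
We take $\tP=P\oplus\Z\La_0\oplus\Z\delta$, and scale the form so that
\begin{equation}\label{eqn:norm}
|\la+k\La_0+m\delta|^2=|\la|^2+2km .
\end{equation}
The form is rational and positive definite on $P$.

We recall the modules of \cite{Kat22}. Let $k>0$ and $\la\in P$. Each weight of
positive level is $\tW$-conjugate to a unique dominant weight. So there are a thin
Demazure module $D^{(k)}_\la$ generated in weight $\la+k\La_0$ and a thick
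Demazure module $\widehat\bD^{(k)}_\la$ generated in weight $\la-k\La_0$. Let
$\bD^{(k)}_\la$ be the quotient of $\widehat\bD^{(k)}_\la$ by the sum of the
thick Demazure modules properly contained in it.

For $\la\in P^+$, put $W^{(k)}_\la:=D^{(k)}_{w_0\la}$ and $P_\la:=P(w_0\la)$,
where $J=I$. Let $\bW^{(k)}_\la$ be the quotient of $\widehat\bD^{(k)}_{w_0\la}$
by the sum of its thick Demazure submodules that are generated in positive
degree.

\section{A vanishing theorem}\label{sec:van}

For $x\in\wth^*_\R$, let $U_x:=U(\tb)\otimes_{U(\wth)}\C_x$, with generator
$\bv_x$. Let $A(x)$ be the quotient of $U_x$ by the submodule generated by all
weight spaces $(U_x)_\nu$ with $\nu\ne x$ and $|\nu|^2\ge|x|^2$.

\begin{thm}\label{thm:van}
Let $x,x',\nu\in\wth^*_\R$.
\begin{enumerate}
\item If $|\nu|^2<|x|^2$, then $H_p(\tn,A(x))_\nu=0$ for all $p$.
\item If $(\nu,\al_i)<0$ for all $i\in\tI$, then
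$H_1(\tn,A(x)\otimes A(x'))_\nu=0$.
\item If $n$ is an integer with $0\le n<-\langle\nu,\al_i^\vee\rangle$, then
$E_i^n$ is injective on $A(x)_\nu$.
\end{enumerate}
\end{thm}

The modules $A(x)$ are defined over $\R$, and it suffices to prove the theorem
for their real forms. We work over $\R$ until \S\ref{subsec:integral}.

\subsection{Two identities}

Using (K3), choose an orthonormal basis $\{e_a\}$ of $\tn_\R$ consisting of root
vectors. Let $\al_a$ be the root of $e_a$, and write
$[e_a,e_b]=\sum_c\Gamma_{ab}^ce_c$. On $\bigwedge\tn_\R$, let $\ep_a$ be exterior
multiplication by $e_a$, and let $\iota_a$ be its adjoint. We normalize the sign
of $\partial_0$ by $\partial_0(e_a\wedge e_b)=[e_a,e_b]$. With $\{\,,\}$ denoting
the anticommutator, we have
\begin{equation}\label{eqn:cartan}
\{\ep_a,\iota_b\}=\delta_{ab},\qquad
\{\partial_0,\ep_c\}=\ad e_c=\sum_{a,b}\Gamma_{cb}^a\,\ep_a\iota_b .
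\end{equation}

Let $A$ be an $\tn_\R$-module graded by weights in a translate of $Q_+$, with
finite-dimensional weight spaces. Give $A$ any inner product for which the weight
spaces are orthogonal, and let $e_a^*$ be the adjoint of $e_a$ acting on $A$. The
complex $C_\bullet=\bigwedge^\bullet\tn_\R\otimes A$, with boundary
$\partial=\sum_a\iota_a\otimes e_a+\partial_0\otimes1$, computes
$H_\bullet(\tn_\R,A)$. Its weight spaces are finite-dimensional, and all sums
below are finite on each of them. Put $\square=\{\partial,\partial^*\}$.

We define the \emph{curvature} of $A$ to be
$\bR:=\sum_{a,b}\ep_a\iota_b\otimes R_{ab}$, where
\begin{equation}\label{eqn:R}
R_{ab}:=[e_a^*,e_b]+\sum_c\bigl(\Gamma_{cb}^a\,e_c^*+\Gamma_{ca}^b\,e_c\bigr)
+\delta_{ab}\,(\mu+\rho,\al_a)\qquad\text{on }A_\mu .
\end{equation}

\begin{lem}\label{lem:kostant}
On the part of $\bigwedge\tn_\R\otimes A_\mu$ of total weight $\nu$, we have
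\[
\square=1\otimes\sum_ae_ae_a^*+\tfrac12\bigl(|\mu|^2-|\nu|^2\bigr)+\bR .
\]
\end{lem}

\begin{proof}
We have $\{\iota_b\otimes e_b,\ep_a\otimes e_a^*\}
=\delta_{ab}\otimes e_ae_a^*+\ep_a\iota_b\otimes[e_a^*,e_b]$. Together with
\eqref{eqn:cartan} and its adjoint, this gives
\[
\square=1\otimes\sum_ae_ae_a^*+\sum_{a,b}\ep_a\iota_b\otimes
\Bigl([e_a^*,e_b]+\sum_c(\Gamma_{cb}^ae_c^*+\Gamma_{ca}^be_c)\Bigr)
+\square_0\otimes1 .
\]
Put $\gamma=\nu-\mu$. The middle term is $\bR-(\mu+\rho,\gamma)$, and the last is
$(\rho,\gamma)-\frac12|\gamma|^2$ by (K4). The scalars add up to
$\frac12(|\mu|^2-|\nu|^2)$.
\end{proof}

\begin{lem}\label{lem:bochner}
Let $y=\sum_ae_a\otimes y_a\in C_1$ have weight $\nu$. Put
$y_{ab}=\sum_c\Gamma_{ab}^cy_c$ and $z_{ab}=e_a^*y_b+y_{ab}$. Then
\[
\langle\bR y,y\rangle=\|\partial y\|^2-\sum_{a,b}\langle z_{ab},z_{ba}\rangle
+\sum_a(\nu-\rho,\al_a)\|y_a\|^2 .
\]
\end{lem}

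\begin{proof}
We have $\langle\bR y,y\rangle=\sum_{a,b}\langle R_{ab}y_b,y_a\rangle$ and
$\partial y=\sum_ae_ay_a$, and $y_a$ has weight $\nu-\al_a$. So \eqref{eqn:R}
gives
\begin{align*}
\langle\bR y,y\rangle={}&\|\partial y\|^2
-\sum_{a,b}\langle e_a^*y_b,e_b^*y_a\rangle
+2\sum_{a,b}\langle e_a^*y_b,y_{ab}\rangle\\
&+\sum_a(\nu-\al_a+\rho,\al_a)\|y_a\|^2 .
\end{align*}
Since $y_{ba}=-y_{ab}$, the two double sums together equal
$-\sum_{a,b}\langle z_{ab},z_{ba}\rangle-\sum_{a,b}\|y_{ab}\|^2$. Finally, (K4)
gives
\[
\sum_{a,b}\|y_{ab}\|^2=2\|(\partial_0^*\otimes1)y\|^2
=2\langle(\square_0\otimes1)y,y\rangle
=\sum_a(2\rho-\al_a,\al_a)\|y_a\|^2 .\qedhere
\]
\end{proof}

\subsection{Positivity of the curvature}

Now take $A=A(x)$, and put $\kappa(\nu)=\frac12(|x|^2-|\nu|^2)$. We define inner
products on the spaces $A_\mu$ by induction on $\hgt(\mu-x)$, starting with
$\|\bv_x\|=1$. Let $\mu\neq x$ be a weight of $A$. Then $\kappa(\mu)>0$, the map
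$\partial\colon(C_1)_\mu\to A_\mu$ is surjective, and its source already has an
inner product. We set $\|\partial y\|^2:=\kappa(\mu)\|y\|^2$ for
$y\in(\ker\partial)^\perp$.

With this choice, $\sum_ae_ae_a^*=\partial\partial^*=\kappa(\mu)$ on $A_\mu$. The
same holds trivially for $\mu=x$. Lemma~\ref{lem:kostant} therefore reads
\begin{equation}\label{eqn:box}
\square=\kappa(\nu)+\bR\qquad\text{on }(C_\bullet)_\nu .
\end{equation}

\begin{prop}\label{prop:pos}
The curvature $\bR$ of $A(x)$ is positive semidefinite.
\end{prop}

\begin{proof}
We prove this on $(C_p)_\nu$, for all $p$, by induction on $\hgt(\nu-x)$. For
$p=0$ we have $\bR=0$.

Let $p\ge2$ and $z\in(C_p)_\nu$. For each set $S$ of $p-1$ indices, let $\iota_S$
be the product of the $\iota_a$ $(a\in S)$ in some order. Expanding in the
monomial basis of $\bigwedge^{p-1}\tn_\R$, we find
\[
\langle\bR z,z\rangle=\sum_{a,b}\langle R_{ab}\,\iota_bz,\iota_az\rangle
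=\sum_S\sum_{a,b}\langle R_{ab}\,\iota_b\iota_Sz,\iota_a\iota_Sz\rangle
=\sum_S\langle\bR\,\iota_Sz,\iota_Sz\rangle .
\]
Each $\iota_Sz$ is a $1$-chain of weight $<\nu$, so the sum is nonnegative.

Let $p=1$. By \eqref{eqn:box}, we must show that $\square\ge\kappa(\nu)$ on
$(C_1)_\nu$. If $\kappa(\nu)\le0$, this holds because $\square\ge0$. Suppose that
$\kappa(\nu)>0$. The kernel $Z$ of $U_x\to A$ is generated in weights where
$\kappa\le0$. As $U_x$ is free, $H_1(\tn_\R,A)$ embeds in $Z/\tn_\R Z$, and hence
$H_1(\tn_\R,A)_\nu=0$. So for each eigenvector $y\in(C_1)_\nu$ of $\square$, one
of $\partial y$ and $\partial^*y$ is nonzero. It is an eigenvector in $(C_0)_\nu$
or $(C_2)_\nu$ with the same eigenvalue. By the cases $p=0,2$, this eigenvalue is
at least $\kappa(\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:van}]
(1) By \eqref{eqn:box} and Proposition~\ref{prop:pos}, $\square$ is positive
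definite in weight $\nu$. So the complex is exact in that weight.

(2) Give $A=A(x)\otimes A(x')$ the product inner product. By \eqref{eqn:R},
\[
R^A_{ab}=R^{A(x)}_{ab}\otimes1+1\otimes R^{A(x')}_{ab}-\delta_{ab}(\rho,\al_a).
\]
Apply Proposition~\ref{prop:pos} to each factor, expanding in an orthonormal basis
of the other. We get
$\langle\bR y,y\rangle\ge-\sum_a(\rho,\al_a)\|y_a\|^2$ for all $y\in C_1$. By
Lemma~\ref{lem:bochner}, every $1$-cycle $y$ of weight $\nu$ thus satisfies
\begin{equation}\label{eqn:ineq}
\sum_{a,b}\langle z_{ab},z_{ba}\rangle\le\sum_a(\nu,\al_a)\|y_a\|^2 .
\end{equation}

Put $m_a=\hgt\al_a$. In a given homology class, choose the cycle $y$ that is
orthogonal to all boundaries for the modified inner product
$\sum_am_a\langle y_a,y_a'\rangle$. Pairing $y$ with
\[
\partial(e_a\wedge e_b\otimes v)
=e_b\otimes e_av-e_a\otimes e_bv+[e_a,e_b]\otimes v\qquad(v\in A)
\]
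gives $m_be_a^*y_b-m_ae_b^*y_a+(m_a+m_b)y_{ab}=0$, that is,
$m_bz_{ab}=m_az_{ba}$. The left side of \eqref{eqn:ineq} is therefore
nonnegative. Since $(\nu,\al_a)<0$ for all $a$, we conclude that $y=0$.

(3) Let $e=e_a$ be the basis vector proportional to $E_i$. Applied to the chains
$e\otimes v$, Proposition~\ref{prop:pos} says that
\[
\|ev\|^2-\|e^*v\|^2+(\mu+\rho,\al_i)\|v\|^2\ge0\qquad(v\in A(x)_\mu).
\]
Let $v\in A(x)_\nu$ satisfy $e^rv\ne0=e^{r+1}v$, and let $v_0,\dots,v_r$ be unit
vectors proportional to $v,\dots,e^rv$. Their span is $e$-stable, so
\[
\sum_j\|ev_j\|^2=\sum_{j,l}\langle ev_j,v_l\rangle^2\le\sum_l\|e^*v_l\|^2 .
\]
Hence $\sum_{j=0}^r(\nu+j\al_i+\rho,\al_i)\ge0$. This means that
$r+1\ge-\langle\nu,\al_i^\vee\rangle>n$, so $e^nv\ne0$.
\end{proof}

\subsection{Integral weights}\label{subsec:integral}

We return to complex coefficients, and allow some weights on the boundary of the
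ball.

\begin{defn}
Let $J\subset\tI$ be any subset and $\la\in\tP$. Write $\nu\lhd_J\la$ if
\[
|\nu|^2<|\la|^2,\qquad\text{or}\qquad
|\nu|^2=|\la|^2\ \text{ and }\ 0\ne\nu-\la\in Q_J .
\]
Let $M_J(\la)$ be the largest quotient of $U_\la$ whose weights $\nu\ne\la$ all
satisfy $\nu\lhd_J\la$. We put $M(\la):=M_{\tI}(\la)$. This is the largest
quotient of $U_\la$ whose weights have norm at most $|\la|^2$.
\end{defn}

\begin{cor}\label{cor:van}
Let $J\subset\tI$ and $\la,\mu,\nu\in\tP$.
\begin{enumerate}
\item If $\nu\lhd_J\la$, then $H_p(\tn,M_J(\la))_\nu=0$ for all $p$.
\item If $\xi\in\tP$ is dominant, then $T_1(M(\la)\otimes\C_\xi,M_J(\mu))=0$.
\item If $n=-\langle\nu,\al_i^\vee\rangle\ge0$, then $E_i^n$ is injective on
$M(\la)_\nu$.
\end{enumerate}
\end{cor}

\begin{proof}
Each assertion involves only the weight spaces of height at most $N$ above the
generators, for some $N\ge1$. Choose $\eta_J\in\wth_\R^*$ with $(\eta_J,\al_i)=1$
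for $i\in J$ and $(\eta_J,\al_i)=-N$ for $i\notin J$. For $\beta\in Q_+$ with
$0<\hgt\beta\le N$, we have $(\eta_J,\beta)>0$ if and only if $\beta\in Q_J$. For
$x=\la-t\eta_J$ we have
\[
|x+\beta|^2-|x|^2=|\la+\beta|^2-|\la|^2-2t(\eta_J,\beta).
\]
If $t>0$ is small, then for these finitely many $\beta$ this number is negative
exactly when $\la+\beta\lhd_J\la$. Thus $M_J(\la)$ and
$A(x)\otimes\C_{t\eta_J}$ agree up to height $N$.

Now (1) and (3) follow from the corresponding parts of Theorem~\ref{thm:van}. For
(2), apply Theorem~\ref{thm:van}(2) to $x=\la-t\eta_{\tI}$, $x'=\mu-t'\eta_J$ and
the weight $-\xi-t\eta_{\tI}-t'\eta_J$, where $t,t'$ are small and $0<Nt'<t$.
\end{proof}

\section{Identification with Demazure modules}\label{sec:dem}

\begin{thm}\label{thm:dem}
For each $\la\in\tP$, the $\tb$-module $M(\la)$ embeds in an integrable
$\tg$-module $L$ that is generated by $\bv_\la$ and whose weights have norm at
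most $|\la|^2$. If $\La$ is dominant and $\la\in\tW\La$, then $L=L(\La)$. If
$\la\in-\tW\La$, then $L=L(\La)^\vee$. In these two cases, $M(\la)$ is
respectively a thin and a thick Demazure module.
\end{thm}

We first treat one simple root. Write $\gp_i,\gl_i,\fC_i$ for the case $J=\{i\}$,
and put $\gb_i=\wth\oplus\C E_i$.

\begin{lem}\label{lem:step}
Let $n=\langle\la,\al_i^\vee\rangle$. If $n\le0$, then $M(\la)$ extends to an
object of $\fC_i$. If $n>0$, then the map $M(\la)\to M(s_i\la)$ given by
$\bv_\la\mapsto E_i^n\bv_{s_i\la}$ is injective.
\end{lem}

\begin{proof}
The map exists by the maximality of $M:=M(\la)$. Each line $\mu+\Z\al_i$ contains
finitely many weights of $M$. So, over $\gb_i$, the module $M$ is a direct sum of
finite strings $S$, each with a basis $v,E_iv,\dots,E_i^rv$. If $v$ has weight
$\mu$, then $r\ge-\langle\mu,\al_i^\vee\rangle$ by Corollary~\ref{cor:van}(3).
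Hence the simple $\gl_i$-module of highest weight $\mu+r\al_i$ is
finite-dimensional and contains $S$.

Consider $\widehat M=U(\gp_i)\otimes_{U(\tb)}M
=\bigoplus_SU(\gl_i)\otimes_{U(\gb_i)}S$. Let $Z$ be the intersection of the
kernels of all $\gl_i$-maps $\phi\colon\widehat M\to V$ with $\dim V<\infty$. For
each such $\phi$ and each finite-dimensional $\gl_i$-submodule $Y\subset\gp_i$,
the map $\widehat M\to\Hom(Y,V)$, $m\mapsto(X\mapsto\phi(Xm))$, is of the same
kind. Since $\gp_i$ is the sum of such $Y$, the subspace $Z$ is $\gp_i$-stable.

Put $N=\widehat M/Z$. By the first paragraph, $M$ embeds in $N$. Each
$U(\gl_i)\otimes_{U(\gb_i)}S$ has a finite filtration by Verma modules whose
highest weights occur in $S$. So $N$ is a direct sum of finite-dimensional simple
$\gl_i$-modules whose highest weights occur in $M$. In particular, the weights of
$N$ have norm at most $|\la|^2$.

If $n\le0$, then $|\la-\al_i|^2>|\la|^2$. Hence $F_i\bv_\la=0$ in $N$, and
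$N=U(\tb)\bv_\la=M$. If $n>0$, then $|\la+\al_i|^2>|\la|^2$, so $E_i\bv_\la=0$,
and $E_i^nF_i^n\bv_\la$ is a nonzero multiple of $\bv_\la$. The assignment
$\bv_{s_i\la}\mapsto F_i^n\bv_\la$ defines a map $M(s_i\la)\to N$. The composite
$M\to M(s_i\la)\to N$ is a nonzero multiple of the embedding, so the first map is
injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dem}]
We use the following observation. A linear map between integrable
$\mathfrak{sl}_2$-modules that commutes with $E$ and has negative weight is zero.
Indeed, for finite-dimensional $V,V'$, the module $\Hom(V,V')$ has no highest
weight vector of negative weight.

Choose a sequence $i_1,i_2,\dots$ in which every element of $\tI$ occurs
infinitely often. Put $\la_0=\la$. Let $\la_r=s_{i_r}\la_{r-1}$ if
$\langle\la_{r-1},\al_{i_r}^\vee\rangle>0$, and $\la_r=\la_{r-1}$ otherwise.
Lemma~\ref{lem:step} gives inclusions $M(\la_0)\subset M(\la_1)\subset\cdots$
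with $M(\la_r)\in\fC_{i_r}$ for $r\geq1$. Let $L$ be their union.

If $r<r'$ and $i_r=i_{r'}=i$, then the inclusion
$\phi\colon M(\la_r)\to M(\la_{r'})$ commutes with $F_i$, by the observation
applied to $F_i\phi-\phi F_i$. So the $\tb$-module $L$ lies in $\fC_i$ for every
$i$. For $j\ne i$ and $a_{ij}=\langle\al_j,\al_i^\vee\rangle$, the operator
$(\ad F_i)^{1-a_{ij}}F_j$ commutes with $E_i$ and has $\al_i^\vee$-weight
$a_{ij}-2<0$. It therefore vanishes, and $L$ is an integrable $\tg$-module by
(K1). It is generated by $\bv_\la$, since
$\bv_{\la_r}\in\C[F_{i_r}]\bv_{\la_{r-1}}$.

If $\la\in\tW\La$, then the Weyl group carries $\bv_\la$ to a generator of $L$ of
weight $\La$. All $E_i$ kill this generator, because $|\La+\al_i|^2>|\La|^2$. So
$L=L(\La)$ by (K1). The case $\la\in-\tW\La$ is the same, with $F_i$ in place of
$E_i$.
\end{proof}

\begin{lem}\label{lem:parab}
If $J$ is of finite type and $\la\in\tP_J^-$, then $M(\la)$ and $M_J(\la)$ are
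quotients of $P(\la)$ in $\fC_J$. In particular, both have head $V(\la)$.
\end{lem}

\begin{proof}
We work in the module $L$ of Theorem~\ref{thm:dem}. A vector of weight $\mu$ with
$|\mu|^2=|\la|^2$ is killed by $F_i$ if $\langle\mu,\al_i^\vee\rangle\le0$, and by
$E_i$ if $\langle\mu,\al_i^\vee\rangle\ge0$. In particular $F_i\bv_\la=0$ for
$i\in J$, which proves the claim for $M(\la)$.

We have $M_J(\la)=M(\la)/U(\tb)Z$, where $Z$ is the sum of the spaces
$M(\la)_\mu$ with $|\mu|^2=|\la|^2$ and $\mu\notin\la+Q_J$. Let $i\in J$ and
$z\in Z_\mu$, and put $n=\langle\mu,\al_i^\vee\rangle$. If $n\le0$, then
$F_iz=0$. If $n>0$, then $F_iz$ is a multiple of $E_i^{n-1}F_i^nz$, and
$F_i^nz\in Z$. So $U(\tb)Z$ is $\gp_J$-stable.
\end{proof}

\begin{cor}\label{cor:dict}
Let $\tg$ be affine and $k>0$. For $\la\in P$ in the first line and $\la\in P^+$
in the second, we have
\begin{align*}
D^{(k)}_\la&=M(\la+k\La_0),&\bD^{(k)}_\la&=M_\emptyset(\la-k\La_0),\\
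W^{(k)}_\la&=M(w_0\la+k\La_0),&\bW^{(k)}_\la&=M_I(w_0\la-k\La_0).
\end{align*}
Adding $m\delta$ to a weight on the right tensors the module with $\C_{m\delta}$.
Parts {\rm(1)} and {\rm(2)} of Theorem~\ref{f:main} hold.
\end{cor}

\begin{proof}
The identities follow from Theorem~\ref{thm:dem}, since the weights of maximal
norm are the extremal ones by (K2). The remaining claims follow from
\eqref{eqn:norm} and Lemma~\ref{lem:parab}.
\end{proof}

\section{Statement of the main theorems}\label{sec:statement}

From now on $J$ is of finite type, and $\Hom$ and $\Ext$ are taken in $\fC_J$
unless another category is shown. For $\la\in\tP^-_J$ we use one of the following
two conventions:
\[
\begin{array}{lll}
\text{\emph{thin case}:}&\Delta(\la)=M(\la),&\nabla(\la)=M_J(\la^*)^\vee;\\[2pt]
\text{\emph{thick case}:}&\Delta(\la)=M_J(\la),&\nabla(\la)=M(\la^*)^\vee.
\end{array}
\]
In both cases $\Delta(\la)$ is generated by $V(\la)$, and every nonzero submodule
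of $\nabla(\la)$ contains $V(\la)$.

\subsection{Orthogonality}

\begin{thm}\label{thm:dual}
In both cases, $\Ext^p(\Delta(\la),\nabla(\mu))$ is $\C$ if $p=0$ and $\la=\mu$,
and is zero otherwise.
\end{thm}

\begin{cor}\label{cor:dual}
Let $\tg$ be affine, $k>0$ and $m\in\Z$. Then
\begin{align*}
\dim\Ext^p_{\fC_\emptyset}(\bD^{(k)}_\la\otimes\C_{m\delta},(D^{(k)}_\mu)^*)
&=\delta_{p,0}\,\delta_{m,0}\,\delta_{\la,-\mu}&&(\la,\mu\in P),\\
\dim\Ext^p_{\fC_I}(\bW^{(k)}_\la\otimes\C_{m\delta},(W^{(k)}_\mu)^*)
&=\delta_{p,0}\,\delta_{m,0}\,\delta_{\la,\mu^\dagger}&&(\la,\mu\in P^+).
\end{align*}
Moreover, Theorem~\ref{f:main}{\rm(3)} holds.
\end{cor}

\subsection{A criterion for filtrations}

A \emph{$\Delta$-filtration} of $M\in\fC_J$ is a finite or infinite chain of
submodules $M=M^0\supset M^1\supset\cdots$ with $\bigcap_rM^r=0$, in which each
$M^r/M^{r+1}$ is some $\Delta(\la)$. We write $(M:\Delta(\la))$ for the number of
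times that $\Delta(\la)$ occurs.

\begin{thm}\label{thm:crit}
Let $M\in\fC_J$ be bounded.
\begin{enumerate}
\item If $M$ has a $\Delta$-filtration, then $\Ext^{p}(M,\nabla(\la))=0$ for
$p>0$ and $(M:\Delta(\la))=\dim\Hom(M,\nabla(\la))$, for all $\la$.
\item Suppose that $\Ext^1(M,\nabla(\la))=0$ for all $\la$. Then $M$ has a
$\Delta$-filtration in each of the following situations:
\begin{enumerate}
\item[\rm(a)] $M$ is finite-dimensional.
\item[\rm(b)] $\tg$ is affine, $M$ has a positive level in the thin case or a
negative level in the thick case, and $M$ is generated in a set of weights whose
norms are bounded below.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{rem}
The last condition in (b) holds if $M$ is finitely generated, which is all that
Theorem~\ref{f:main} requires. By \eqref{eqn:norm}, it also holds if $M$ has
positive level and its degrees are bounded below.

In \cite[\S5.2]{Kat22} the thick criterion is stated without such a condition,
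but one is needed if filtrations are indexed by $\Z_{\ge0}$. Take
$\g=\mathfrak{sl}_2$, $V=\C^2$ and $B=\C[z_1,z_2]^{\mathfrak S_2}$, and consider
the $\g[z]$-module
\[
M=(S^2V\otimes B)\oplus\bigl(\textstyle\bigwedge^2V\otimes(z_1-z_2)^{-1}B\bigr)
\subset V\otimes V\otimes\C(z_1,z_2).
\]
It contains the global Weyl module $\bW^{(1)}_{2\varpi}=S^2(V[z])$, and the
quotient is an infinite direct sum of shifts of $\bW^{(1)}_0=\C$. So $M$
satisfies the $\Ext^1$-condition. By comparing characters, a filtration would
have exactly one nontrivial factor. The submodule following that factor would be
infinite-dimensional and $\g[z]$-invariant elementwise. But $M$ has no nonzero
invariant vector.
\end{rem}

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{Proof of the orthogonality}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
By Lemma~\ref{lem:ext} and the symmetry of $T_p$, both cases amount to
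\begin{equation}\label{eqn:T}
\dim T_p(M(\la),M_J(\mu))=\delta_{p,0}\,\delta_{\mu,\la^*}
\qquad(\la,\mu\in\tP_J^-).
\end{equation}
Only finitely many weight spaces of either module contribute. So we may replace
either module by a finite-dimensional quotient, filter it by one-dimensional
modules, and use $T_p(M,\C_\nu)=H_p(\tn,M)_{-\nu}$.

If $|\la|^2<|\mu|^2$, we filter $M(\la)$. All terms vanish by
Corollary~\ref{cor:van}(1) for $M_J(\mu)$.

If $|\la|^2\ge|\mu|^2$, we filter $M_J(\mu)$. By Corollary~\ref{cor:van}(1) for
$M(\la)$, the only nonzero terms are copies of $H_0(\tn,M(\la))_\la=\C$. So
$T_p=0$ for $p>0$, and $\dim T_0=\dim M_J(\mu)_{-\la}$. Now the weights of
$M_J(\mu)$ of norm at least $|\mu|^2$ lie in $\mu+Q_J$, so they are the extremal
weights of $V(\mu)$, each with multiplicity one. Since $-\la$ is dominant for
$\gl_J$, it is one of them exactly when $\mu=\la^*$.
\end{proof}

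\begin{proof}[Proof of Corollary~\ref{cor:dual}]
The two formulas are the cases $J=\emptyset$ and $J=I$ of Theorem~\ref{thm:dual},
by Corollary~\ref{cor:dict}. In $\mathcal C$, the Koszul resolution shows that
$\Ext^p_{\mathcal C}(\bW^{(k)}_\la,(W^{(k)}_\mu)^*)$ is dual to
\[
H_p(\gu_I,\bW^{(k)}_\la\otimes W^{(k)}_\mu)^{\g}
=\bigoplus_{m\in\Z}T_p(\bW^{(k)}_\la\otimes\C_{m\delta},W^{(k)}_\mu).
\]
So Theorem~\ref{f:main}(3) follows from the second formula.
\end{proof}

\subsection{A finiteness lemma}

Let $\preceq$ be the transitive relation on $\tP_J^-$ generated by the rule that
$\mu\preceq\la$ if $V(\mu)$ is a constituent of $\Delta(\la)$ or $\nabla(\la)$. In
such a step we have $|\mu|^2\le|\la|^2$. If the norms are equal and $\mu\ne\la$,
then the step comes from $M(\la)$ in the thin case and from $M(\la^*)^\vee$ in the
thick case, so that
\begin{equation}\label{eqn:tie}
\mu>\la\quad\text{(thin case)},\qquad\mu^*>\la^*\quad\text{(thick case)}.
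\end{equation}
Hence $\preceq$ is a partial order. The next lemma serves only to arrange
infinite filtrations in a sequence.

\begin{lem}\label{lem:fin}
Let $\tg$ be affine and $c\in\R$.
\begin{enumerate}
\item If $\la$ has negative level, then $M_J(\la)$ has finitely many weights of
norm $\ge c$.
\item If $\la$ has positive level in the thin case, or negative level in the
thick case, then only finitely many $\mu\preceq\la$ have norm $\ge c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $\la=-w\La$ with $\La$ dominant. Put $L=L(\La)^\vee$ and
$L^u=U(\tb)L_{-u\La}$ for $u\in\tW$, so that $M(\la)=L^w$. The group $\tW$ acts on
the $\wth$-stable subspaces of $L$. Let $Y_r$ be the sum of the weight spaces of
$L$ of height at most $r$ above $-\La$. We claim that
\begin{equation}\label{eqn:Y}
uY_r\subset\sum_{\ell(z)\le r}L^{uz}\qquad(u\in\tW).
\end{equation}
This is clear for $r=0$. We have $Y_{r+1}\subset\sum_iZ_i$, where
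$Z_i=\C[E_i]Y_r$ is $\gl_i$-stable and hence $s_i$-stable. Choose
$u'\in\{u,us_i\}$ with $u'\al_i>0$. Then $uZ_i=u'Z_i\subset U(\tn)\,u'Y_r$, and
\eqref{eqn:Y} follows by induction.

Proper parabolic subgroups of $\tW$ are finite. So every long enough reduced word
splits into $\ell(w)$ blocks that each contain all the simple reflections. Thus
all but finitely many $v$ satisfy $v\ge w$ in the Bruhat order, and hence
$L^v\subset L^w$. Also, $-v\La\in\la+Q_J$ for only finitely many $v$, since the
form is positive definite on $Q_J$ and $\La$ has finite stabilizer. So $L^v$ lies
in the kernel of $L^w\to M_J(\la)$ for all but finitely many $v$. By
\eqref{eqn:Y}, each $\tW$-orbit contains finitely many weights of $M_J(\la)$.

It remains to note that $L$ has finitely many antidominant weights of norm
$\ge c$. Indeed, their restrictions to $\h$ form a finite set, and their degrees
are bounded below by that of $-\La$ and above by \eqref{eqn:norm}.

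(2) Thin Demazure modules are finite-dimensional. Together with (1), this shows
that from each weight there are finitely many generating steps down to weights of
norm $\ge c$. By K\"onig's lemma, it suffices to exclude an infinite chain of
strict steps. Norms lie in a discrete set, so along such a chain the norm would be
eventually constant. By \eqref{eqn:tie}, we would get infinitely many weights with
the same positive level and the same norm, and with degrees bounded below. This
contradicts \eqref{eqn:norm}.
\end{proof}

\subsection{Proof of the criterion}\label{subsec:critproof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
By Lemma~\ref{lem:ext}, $\Ext^\bullet(M,\nabla(\la))$ is computed by a complex
that involves only the weights $\le-\la^*$ of $M$. In particular, it is
finite-dimensional.

(1) For large $r$, the module $M^r$ has no weights $\le-\la^*$. So we may replace
$M$ by $M/M^r$ and apply Theorem~\ref{thm:dual}.

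(2) Put $m_\la=\dim\Hom(M,\nabla(\la))$ and $H=\{\la\mid m_\la\ne0\}$. Each
element of $H$ has finitely many predecessors in $H$. In situation (a), $H$ is
finite, since $V(\la)$ is a constituent of $M$ for $\la\in H$. In situation (b), a
nonzero map $M\to\nabla(\la)$ is nonzero on a generator, so the norms of the
elements of $H$ are bounded below, and Lemma~\ref{lem:fin}(2) applies. We can
therefore list $H$ as $\la_1,\la_2,\dots$, with each $\la$ repeated $m_\la$ times,
so that $\la_r\prec\la_s$ implies $r<s$. If $H$ is empty, then $M$ has no simple
quotient, so $M=0$.

Put $\la=\la_1$. For $\mu\prec\la$ we have
$\Hom(M,V(\mu))\subset\Hom(M,\nabla(\mu))=0$. Every nonzero quotient of $M$ has a
simple quotient, so $\Hom(M,\nabla(\mu)/V(\mu))=0$ for $\mu\preceq\la$. The long
exact sequence of $V(\mu)\subset\nabla(\mu)$ now gives
\[
\Hom(M,V(\la))\ne0,\qquad\Ext^1(M,V(\mu))=0\quad(\mu\preceq\la).
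\]
Grade $\Delta(\la)$ by placing the weight $\la+\sum_in_i\al_i$ in layer
$\sum_{i\notin J}n_i$. Each layer is a finite sum of modules $V(\mu)$ with
$\mu\preceq\la$. So a nonzero map $M\to V(\la)$ lifts, one layer at a time, to a
map $M\to\Delta(\la)$. This map is surjective because $V(\la)$ generates
$\Delta(\la)$.

Let $M^1$ be its kernel. By Theorem~\ref{thm:dual}, for all $\mu$ we have
\[
\Ext^1(M^1,\nabla(\mu))=0,\qquad
\dim\Hom(M^1,\nabla(\mu))=m_\mu-\delta_{\mu,\la_1}.
\]
So we may repeat the argument with the list $\la_2,\la_3,\dots$, and we obtain a
chain with $M^{r-1}/M^r\cong\Delta(\la_r)$. For each $\mu$, we have
$\Hom(M^r,V(\mu))=0$ for large $r$. Given $\nu$, apply this to the finitely many
weights $\mu\le\nu$ of $M$ that lie in $\tP_J^-$. For large $r$, the module $M^r$
then has no minimal weight $\le\nu$, and so $M^r_\nu=0$. Thus $\bigcap_rM^r=0$.
\end{proof}

\section{Branching rules}\label{sec:branch}

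Let $\tg$ be affine. For a module $M$ filtered by shifts of the members $X$ of one
of the four families in Corollary~\ref{cor:dict}, put
$(M:X)_q=\sum_mq^m(M:X\otimes\C_{m\delta})$. Similarly, $[M:V_\la]_q$ is the
graded multiplicity of $V_\la$. We omit twists by multiples of $\La_0$ from this
notation.

\begin{thm}\label{thm:branch}
Let $k>0$.
\begin{enumerate}
\item For $\la,\mu\in P$, the module $D^{(k)}_\mu\otimes\C_{\La_0}$ is filtered by
shifts of the $D^{(k+1)}_\nu$, and $\bD^{(k+1)}_\la\otimes\C_{\La_0}$ is filtered
by shifts of the $\bD^{(k)}_\nu$. We have
\[
(\bD^{(k+1)}_{-\la}:\bD^{(k)}_{-\mu})_q=(D^{(k)}_\mu:D^{(k+1)}_\la)_q .
\]
\item For $\la,\mu\in P^+$, the module $W^{(k)}_\mu\otimes\C_{\La_0}$ is filtered
by shifts of the $W^{(k+1)}_\nu$. The modules $\bW^{(k+1)}_\la\otimes\C_{\La_0}$
and $P_\la\otimes\C_{-k\La_0}$ are filtered by shifts of the $\bW^{(k)}_\nu$. We
have
\[
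(\bW^{(k+1)}_\la:\bW^{(k)}_\mu)_q=(W^{(k)}_\mu:W^{(k+1)}_\la)_q,\qquad
(P_\la:\bW^{(k)}_\mu)_q=[W^{(k)}_\mu:V_\la]_q .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Take $J=\emptyset$ for (1) and $J=I$ for (2). Let $\zeta,\eta\in\tP_J^-$ have
levels $k$ and $k+1$. By Lemma~\ref{lem:ext}, the two spaces
\[
\Ext^p\bigl(M(\zeta)\otimes\C_{\La_0},M_J(\eta^*)^\vee\bigr)
\quad\text{and}\quad
\Ext^p\bigl(M_J(\eta^*)\otimes\C_{\La_0},M(\zeta)^\vee\bigr)
\]
are both dual to $T_p(M(\zeta)\otimes\C_{\La_0},M_J(\eta^*))$. For $p=1$ they
vanish by Corollary~\ref{cor:van}(2). There are no extensions between different
levels, and the first arguments are cyclic. So Theorem~\ref{thm:crit}(2) gives
filtrations of both first arguments. Taking $p=0$, Theorem~\ref{thm:crit}(1) gives
\[
\bigl(M(\zeta)\otimes\C_{\La_0}:M(\eta)\bigr)
=\bigl(M_J(\eta^*)\otimes\C_{\La_0}:M_J(\zeta^*)\bigr).
\]
For $J=\emptyset$ we have $\zeta^*=-\zeta$, and this is (1) by
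Corollary~\ref{cor:dict}. For $J=I$ we have
$(w_0\la+k\La_0+m\delta)^*=w_0\la^\dagger-k\La_0-m\delta$, and we obtain
\begin{equation}\label{eqn:rec1}
(W^{(k)}_\mu:W^{(k+1)}_\la)_q
=(\bW^{(k+1)}_{\la^\dagger}:\bW^{(k)}_{\mu^\dagger})_q .
\end{equation}

The module $P_\la\otimes\C_{-k\La_0}$ is cyclic and projective. By
Theorem~\ref{thm:crit}, it has the stated filtration, and
\begin{equation}\label{eqn:rec2}
\begin{split}
(P_\la:\bW^{(k)}_\mu)_q
&=\sum_mq^m\dim\Hom\bigl(P_\la\otimes\C_{-k\La_0},
(W^{(k)}_{\mu^\dagger})^*\otimes\C_{m\delta}\bigr)\\
&=[W^{(k)}_{\mu^\dagger}:V_{\la^\dagger}]_q .
\end{split}
\end{equation}

Finally, $-w_0$ permutes the simple roots of $\g$ and fixes $\al_0|_\h$, which is
a multiple of a dominant root. So it is induced by a diagram automorphism of $\tg$
that fixes $K$ and $d$. Twisting by this automorphism replaces every index $\nu$
by $\nu^\dagger$. This removes the daggers in \eqref{eqn:rec1} and
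\eqref{eqn:rec2}.
\end{proof}

This completes the proof of Theorem~\ref{f:main}. We end with
Theorem~\ref{f:joseph}.

\begin{thm}\label{thm:joseph}
Let $\tg$ be symmetrizable, let $\La,\xi\in\tP$ be dominant, and let
$D\subset L(\La)$ be a thin Demazure module. Then $D\otimes\C_\xi$ has a finite
filtration by thin Demazure modules.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:dem}, we have $D=M(\la)$ with $\la\in\tW\La$. Take
$J=\emptyset$. By Corollary~\ref{cor:van}(2) and Theorem~\ref{thm:crit}(2)(a), the
module $D\otimes\C_\xi$ is filtered by modules $M(\mu)$. Each such $\mu$ is a
weight of $L(\La)\otimes L(\xi)$, and hence is $\tW$-conjugate to a dominant
weight. By Theorem~\ref{thm:dem} again, $M(\mu)$ is a thin Demazure module.
\end{proof}

\end{document}
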